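\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,fullpage}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Hypothesis}[Theorem]{Hypothesis}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\E{\mathbb E}
\def\PP{\mathbb P}
\def\QQ{\mathbb Q}
\def\eps{\varepsilon}
\def\cH{\mathcal H}
\def\cK{\mathcal K}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cE{\mathcal E}
\def\sP{\mathscr P}
\def\dd{\mathbf d}
\def\bb{\mathbf b}
\def\hh{\mathbf h}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\dv}{div}

\title{Uniqueness by common noise for mean field games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider second order mean field games on the torus in which all the players are transported by the same random velocity field, white in time and of arbitrarily small intensity. In every dimension and for every time horizon we prove that an equilibrium exists and is unique in law. No monotonicity is assumed, and the costs are only Borel measurable with respect to the distribution of the players. If they are Lipschitz continuous, the master field is Lipschitz continuous, the equilibrium is a function of the common noise, and all closed-loop Nash equilibria of the $N$-player games converge to it at an algebraic rate. In potential games, letting the common noise vanish selects the global minimizers.
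\end{abstract}

\maketitle

\section{Introduction}

Let $\T=(\R/2\pi\Z)^d$, and let $\sP$ be the set of the Borel probability measures on $\T$, with the $1$-Wasserstein distance $\dd$. Fix $T,\nu,\eps>0$ and $m_0\in\sP$. In a mean field game with common noise, a representative player chooses the drift $\alpha$ in
\begin{equation}\label{state}
dX_t=\alpha_t\,dt+\sqrt{2\nu}\,dB_t+\eps\sum_k\sigma_k(X_t)\,dW^k_t,\qquad X_0=\xi,
\end{equation}
in order to minimize
\begin{equation}\label{cost}
J(\alpha;m)=\E\Big[\int_0^TL(X_t,\alpha_t,m_t)\,dt+g(X_T,m_T)\Big].
\end{equation}
Here $\xi$ has law $m_0$, the Brownian motion $B$ is private, the Brownian motions $W^k$ are shared by all the players, and the $\sigma_k$ are vector fields. The random flow $(m_t)$ is an equilibrium if $m_t$ is the conditional law of an optimally controlled $X_t$, given the common information. We refer to \cite{LL,HMC} for the origins of the theory and to \cite{CD,CDLL,CDL} for games with common noise.

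Equilibria are in general not unique. The usual uniqueness theorems require a short horizon or a monotonicity condition \cite{LL,CDLL,GMMZ}. Since noise makes ill posed differential equations well posed, it is natural to ask whether a common noise can replace monotonicity; see \cite[Vol.~II, Ch.~3]{CD} and the introductions of \cite{D,BCCD}. The answer is positive for linear-quadratic games \cite{FT}, and for games with finitely many states under a Wright--Fisher noise \cite{BCCD}. In both cases the population is described by a finite dimensional parameter. For continuous state spaces, Delarue \cite{D} lifts the problem to a space of $L^2$ functions and adds an Ornstein--Uhlenbeck forcing, which introduces additional local interactions between the players. Delarue and Ouknine \cite{DO} obtain an intrinsic result in dimension one, using the rearranged stochastic heat equation of \cite{DH}. To our knowledge, for the game \eqref{state}--\eqref{cost} itself, with general costs, the question has remained open in every dimension.

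In this paper we answer it. We fix an integer $s>d/2+3$ and we take
\begin{equation}\label{noise}
(\sigma_k)_{k\ge1}\ \text{ an orthonormal basis of the Sobolev space }\ \cH=H^s(\T;\R^d).
\end{equation}
So the common noise is a homogeneous Gaussian velocity field, which may be as weak as we like and have as many space derivatives as we like. The Lagrangian is $L(x,\alpha,m)=\sup_p\{-\alpha\cdot p-H(x,p,m)\}$, and the following assumption is in force throughout.

\begin{Hypothesis}\label{H1}
The functions $H:\T\times\R^d\times\sP\to\R$ and $g:\T\times\sP\to\R$ are Borel measurable. For every $R>0$, the functions $H(\cdot,\cdot,m)$ are bounded in $C^{s+2}(\T\times\{|p|\le R\})$, and the functions $g(\cdot,m)$ are bounded in $C^{s+1}(\T)$, uniformly in $m$. There is $c_0>0$ such that
$$c_0^{-1}I\le D^2_pH\le c_0I,\qquad |D_xH|\le c_0(1+|p|).$$
\end{Hypothesis}

For instance, we may take $H=|p|^2/2-f(x,m)$ with any Borel $f$ that is bounded in $C^{s+2}$ with respect to $x$. We prove (Theorem \ref{main}) that for all $T,\nu,\eps>0$ and every $m_0$ \emph{an equilibrium exists and is unique in law}. Uniqueness holds among all weak equilibria, so the players may randomize and may coordinate on signals other than $W$.

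More can be said if the data are regular in $m$.

\begin{Hypothesis}\label{H2}
For every $R>0$, the maps $m\mapsto H(\cdot,\cdot,m)$ and $m\mapsto g(\cdot,m)$ are Lipschitz continuous from $(\sP,\dd)$ to $C^{s+1}(\T\times\{|p|\le R\})$ and to $C^{s+1}(\T)$, respectively.
\end{Hypothesis}

In this case the value of the game is $U(t,x,m_t)$, where the master field $U$ is Lipschitz continuous in $m$ on the whole of $[0,T]$. The equilibrium is adapted to $W$ and pathwise unique (Theorem \ref{strong}).

The method has a parallel in Lunardi's paper \cite{Lu} on generalized Mehler semigroups, which combines two facts. First, a noise need not be differentiable in all directions in order to regularize: differentiability along the range of the underlying deterministic semigroup is enough (see also \cite{LR}). Second, time regularity places a function in an interpolation space between the ambient space and the domain of the generator, and this yields space regularity. In our setting, an analogue of the second fact makes an analogue of the first one applicable.

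Our noise is differentiable along $\cH$. It can therefore absorb the optimal feedback, by a change of probability, if the value function $u$ belongs to $H^{s+1}$. This seems to ask too much, because $u$ solves an equation driven by a velocity field having less than $s-d/2$ derivatives, and a smoother noise has a smaller space $\cH$. However, the noise enters the drift of $u$ only through an It\^o--Wentzell correction, and this correction takes values in $H^s$ (Lemma \ref{trace}). As a consequence $u$ is a semimartingale in $H^s$, with values in the interpolation space $(H^s,H^{s+2})_{1/2,2}=H^{s+1}$. After the change of probability the population no longer depends on the control, and the game reduces to a single backward equation. We work in the Hilbert scale, where the trace theorem is classical, and no result of \cite{Lu} is needed in the proofs.

Removing a drift by means of a transport noise is a known device for forward equations. It was used by Marx \cite{M} for McKean--Vlasov equations and by Galeati and Luo \cite{GL} in fluid dynamics. The weak formulation of forward-backward systems goes back to \cite{AM,DG}, and stochastic Hamilton--Jacobi equations to \cite{P}. What has to be shown here is that the drift, which is an unknown of the problem, is regular enough to be removed.

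Section \ref{appl} contains two applications. The first one concerns the convergence problem. If $m^N$ is the empirical flow of any closed-loop $\eta$-Nash equilibrium of the $N$-player game, then for every $\theta<1$ and every $1$-Lipschitz function $\Psi$ on $C([0,T];\sP)$,
\begin{equation}\label{rate}
|\E\Psi(m^N)-\E\Psi(m)|\le C_\theta\big(\sqrt\eta+N^{-1/\max\{d,4\}}\big)^\theta .
\end{equation}
For comparison, the rates of \cite{CDLL} rely on monotonicity, while the general theorems of \cite{La,LLF} identify the limit points as weak equilibria and give no rate. The second application concerns selection: in a potential game the equilibrium concentrates, as $\eps\to0$, on the global minimizers of the potential. This extends to continuous state spaces the principle proved in \cite{CeD} for finitely many states; see \cite{DFT} for a linear-quadratic example.

Our proofs need $\nu>0$ and smoothness in $x$, so they do not cover first order games or local couplings. We do not address the differentiability of $U$ with respect to $m$.

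\section{Sobolev spaces and transport noise}

\subsection{Function spaces}

We write $\langle l\rangle=(1+|l|^2)^{1/2}$ for $l\in\Z^d$. The norm of $\cH$ is given by $|\beta|_\cH^2=\sum_l\langle l\rangle^{2s}|\hat\beta(l)|^2$, and we identify $\beta\in\cH$ with its coordinates $(\beta^k)\in\ell^2$ in the basis $(\sigma_k)$. On the scalar spaces $H^r=H^r(\T)$ we use the norms
$$\|u\|_r^2=\sum_{n\in\Z^d}\omega(n)^{2r}|\hat u(n)|^2,\qquad\omega(n)=(\lambda^2+|n|^2)^{1/2},$$
where $\lambda\ge1$ will be fixed in Lemma \ref{trace}. For a sequence $v=(v^k)$ of functions, $\|v\|_r^2=\sum_k\|v^k\|_r^2$, and $\beta\cdot v=\sum_k\beta^kv^k$ for $\beta\in\cH$. The norm and the scalar product of $H^{s+1}$ are denoted simply by $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$. The latter extends to $H^{s+2}\times H^s$, and
$$|\langle u,f\rangle|\le\|u\|_{s+2}\|f\|_s,\qquad\langle u,\Delta u\rangle=-\|u\|_{s+2}^2+\lambda^2\|u\|^2 .$$

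For $u\in H^{s+1}$ and $m\in\sP$ we set
$$\hh(u,m)=H(\cdot,Du(\cdot),m),\qquad\bb(u,m)=-D_pH(\cdot,Du(\cdot),m).$$
Moser's composition estimate \cite[Ch.~13, \S3]{T} gives
\begin{equation}\label{moser}
\|\hh(u,m)\|_s+|\bb(u,m)|_\cH\le C(\|Du\|_\infty)\,(1+\|u\|).
\end{equation}
Since $H^s$ is an algebra, the same estimate for $D_pH$ and $D_p^2H$ shows that $\hh$ and $\bb$, with values in $H^s$ and $\cH$, are Lipschitz continuous in $u$ on bounded subsets of $H^{s+1}$, uniformly in $m$. Under Hypothesis \ref{H2} they are Lipschitz continuous in $(u,m)$ on such sets.

\subsection{The noise}

By \eqref{noise}, $\sum_k\sigma_k(x)\otimes\sigma_k(y)=\sum_l\langle l\rangle^{-2s}e^{il\cdot(x-y)}I$. Setting $\kappa=\sum_l\langle l\rangle^{-2s}$, we get
\begin{equation}\label{cov}
\sum_k\sigma_k\otimes\sigma_k=\kappa I,\qquad\sum_k\partial_i\sigma_k\otimes\sigma_k=0,\qquad\sum_k|D\sigma_k|^2\le C .
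\end{equation}
So $x\mapsto(\sigma_k(x))$ is bounded and Lipschitz continuous with values in $\ell^2$, and the second order part of the generator of \eqref{state} is $a\Delta$, where
$$a=\nu+\eps^2\kappa/2 .$$
The It\^o--Wentzell correction mentioned in the introduction is the operator
$$\cK v=\sum_k\sigma_k\cdot Dv^k .$$
Although $\sum_k|\sigma_k|^2_\cH=\infty$, it takes values in $H^s$. We also need an almost sharp bound for its norm.

\begin{Lemma}\label{trace}
There are $\lambda\ge1$ and $c\in(0,1)$ such that
\begin{equation}\label{K}
\eps^2\|\cK v\|_s^2\le(1-c)(2a-\nu)\|v\|^2
\end{equation}
whenever $\|v\|<\infty$. The same $\lambda$ and $c$ may be used for all $\eps\in(0,1]$.
\end{Lemma}

\begin{proof}
By density we may assume that only finitely many $v^k$ are nonzero. Set $V(y,x)=\sum_k\sigma_k(y)v^k(x)$. Since the $\sigma_k$ are orthonormal in $\cH$,
$$\|v\|^2=\sum_{l,j}\langle l\rangle^{2s}\omega(j)^{2s+2}|\hat V(l,j)|^2 .$$
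The function $\cK v$ is the restriction of $\dv_xV$ to the diagonal, so that $\widehat{\cK v}(n)=\sum_{l+j=n}ij\cdot\hat V(l,j)$. The Cauchy--Schwarz inequality and $|j|\le\omega(j)$ yield
$$\|\cK v\|_s^2\le S\|v\|^2,\qquad S=\sup_n\sum_{l+j=n}\frac{\omega(n)^{2s}}{\langle l\rangle^{2s}\omega(j)^{2s}} .$$
If $l+j=n$ then $\omega(n)\le\omega(j)+|l|$. Hence $\omega(n)^{2s}\le(1+\delta)\omega(j)^{2s}+C_\delta|l|^{2s}$ for every $\delta>0$, with $C_\delta$ independent of $\lambda$, and
$$S\le(1+\delta)\kappa+C_\delta\sum_j(\lambda^2+|j|^2)^{-s}.$$
Let $\eps_0=\max\{\eps,1\}$. Taking first $\delta$ small and then $\lambda$ large we obtain $S\le\kappa+\nu/(2\eps_0^2)$. Then $\eps^2S\le\eps^2\kappa+\nu/2=(2a-\nu)-\nu/2$, and \eqref{K} holds with $c=\nu/(2\nu+2\eps_0^2\kappa)$.
\end{proof}

Let $Y^{t,x}_r$, $r\in[t,T]$, be the solution of \eqref{state} with $\alpha=0$ that starts from $x$ at time $t$. The \emph{free flow} is
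$$\Phi^{t,\mu}_r(W)=\int_\T\Law(Y^{t,x}_r\,|\,W)\,\mu(dx),\qquad\mu\in\sP,$$
and we write $\Phi=\Phi^{0,m_0}$. It is continuous in $r$ and adapted to the increments of $W$ after time $t$. We recall from \cite{K} that $Y$ has the flow property and that $\|\sup_r|Y^{t,x}_r-Y^{t,y}_r|\,\|_{L^4}\le C|x-y|$. Since $B$ has independent increments, the first fact gives $\Phi^{t_0,\mu}_r=\Phi_r^{t,\mu'}$ with $\mu'=\Phi_t^{t_0,\mu}$, for $t_0\le t\le r$. Integrating the second one against an optimal coupling we get
\begin{equation}\label{flow}
\big\|\sup_{r\in[t,T]}\dd(\Phi^{t,\mu}_r,\Phi^{t,\mu'}_r)\big\|_{L^4}\le C\,\dd(\mu,\mu'),\qquad\mu,\mu'\in\sP .
\end{equation}

\section{Backward equations in a random environment}\label{back}

In this section $(\Omega,(\cG_t),\PP)$ is any filtered probability space satisfying the usual conditions, and $W=(W^k)$ is a sequence of independent $(\cG_t)$-Brownian motions. The filtration may be larger than that of $W$. We write $\E_t=\E[\,\cdot\,|\cG_t]$, we denote stochastic exponentials at time $T$ by $\cE$, and $dZ\succeq dA$ means that $Z-A$ is a local submartingale.

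A c\`adl\`ag, locally square integrable martingale $M$ in $H^{s+1}$, with $M_0=0$, splits as
$$M=\sum_k\int v^k\,dW^k+M^\perp,\qquad[M^\perp,W^k]=0 .$$
The letter $v$ always denotes this integrand. The scalar quadratic variation of $M$ satisfies $d[M]\ge\|v\|^2dt$. We study equations of the form
\begin{equation}\label{lin}
du_t=-(a\Delta u_t+\eps\cK v_t+F_t)\,dt+dM_t .
\end{equation}
A solution is a c\`adl\`ag adapted process $u$ in $H^{s+1}$, together with such an $M$, for which $\int_0^T(\|u\|_{s+2}^2+\|F\|_s^2)dt<\infty$ a.s.\ and \eqref{lin} holds in $H^s$. It is \emph{bounded} if $\sup_t\|u_t\|$ is essentially bounded.

\begin{Lemma}\label{energy}
(i) Every solution of \eqref{lin} satisfies
\begin{equation}\label{en}
d\|u\|^2\succeq c\,d[M]+\big(\nu\|u\|_{s+2}^2-2a\lambda^2\|u\|^2-2\langle u,F\rangle\big)dt .
\end{equation}
(ii) Let $F_t=F(t,u_t)$, where $F$ is progressively measurable, and bounded and Lipschitz continuous from $H^{s+1}$ to $H^s$ with deterministic constants. For every $u_T\in L^2(\cG_T;H^{s+1})$ there is a solution such that $\E[\sup_t\|u_t\|^2+[M]_T]<\infty$.
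\end{Lemma}

\begin{proof}
If $du=-(a\Delta u+f)dt+dM$, summing It\^o's formula over the Fourier modes gives
\begin{equation}\label{ito}
d\|u\|^2=\big(2a\|u\|_{s+2}^2-2a\lambda^2\|u\|^2-2\langle u,f\rangle\big)dt+d[M]+2\langle u_-,dM\rangle .
\end{equation}
By \eqref{K}, $2|\langle u,\eps\cK v\rangle|\le(2a-\nu)\|u\|_{s+2}^2+(1-c)\|v\|^2$, and (i) follows.

To prove (ii), let first $f\in L^2(\Omega\times(0,T);H^s)$ be progressively measurable, and set
$$u_t=\E_t\Big[e^{a(T-t)\Delta}u_T+\int_t^Te^{a(r-t)\Delta}f_r\,dr\Big].$$
Each Fourier mode solves $du=-(a\Delta u+f)dt+dM$. For any finite set of modes, \eqref{ito} and the Burkholder--Davis--Gundy inequality give
$$\E\Big[\sup_t\|u_t\|^2+\int_0^T\|u\|^2_{s+2}dt+[M]_T\Big]\le C\,\E\Big[\|u_T\|^2+\int_0^T\|f\|_s^2dt\Big].$$
So the Fourier series converge in these norms. Now we take $f=\eps\cK v'+F(\cdot,u')$ and we consider the map $(u',v')\mapsto(u,v)$. Denote differences by $\delta$. Since $2|\langle u,f\rangle|\le2a\|u\|_{s+2}^2+\|f\|_s^2/(2a)$, from \eqref{ito} and \eqref{K} we get, for $\gamma>0$,
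\begin{align*}
\E\int_0^Te^{\gamma t}\big((\gamma-2a\lambda^2)\|\delta u\|^2+\|\delta v\|^2\big)dt
&\le\frac1{2a}\,\E\int_0^Te^{\gamma t}\|\delta f\|_s^2\,dt\\
&\le\E\int_0^Te^{\gamma t}\Big(C\|\delta u'\|^2+\big(1-\frac c2\big)\|\delta v'\|^2\Big)dt,
\end{align*}
with $C$ independent of $\gamma$. For large $\gamma$ the map is a contraction.
\end{proof}

We shall evaluate solutions along trajectories. Let $X$ solve \eqref{state} in a filtration for which $(B,W)$ is a Brownian motion and $M$ is still a local martingale. Define $z=(z_1,\dots,z_d)$, with values in $(H^{s+1})^d$, by $d[M,B]=z\,dt$. Since $s-1>d/2+2$, the map $x\mapsto\delta_x$ is of class $C^2$ with values in $H^{1-s}$. The product rule for the duality between $u_t$ and $\delta_{X_t}$ gives the It\^o--Wentzell formula
\begin{equation}\label{IW}
\begin{split}
d\,u_t(X_t)={}&\big(\alpha_t\cdot Du_t-F_t+\sqrt{2\nu}\dv z_t\big)(X_t)\,dt\\
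&+(dM_t)(X_t)+Du_t(X_t)\cdot\Big(\sqrt{2\nu}\,dB_t+\eps\sum_k\sigma_k(X_t)dW^k_t\Big).
\end{split}
\end{equation}
The same argument applies to the $H^{s-1}$-valued semimartingale $\partial_iu$. In that case $M$ is replaced by $\partial_iM$, and $F$ by $\partial_iF+\eps\sum_k\partial_i\sigma_k\cdot Dv^k$. If $M$ is independent of $B$, then $z=0$.

An \emph{environment} is a continuous adapted process $m$ with values in $\sP$. The associated Hamilton--Jacobi equation is
\begin{equation}\label{HJ}
du=-\big(a\Delta u+\eps\cK v-\hh(u,m)\big)dt+dM,\qquad u_T=g(\cdot,m_T).
\end{equation}

\begin{Proposition}\label{reg}
There is $R_0>0$ such that for every environment, equation \eqref{HJ} has a solution with
\begin{equation}\label{R0}
\sup_t\big(\|u_t\|+|\bb(u_t,m_t)|_\cH+\|\bb(u_t,m_t)\|_{C^1}\big)\le R_0\ \text{ a.s.},\qquad\E[M]_T\le R_0^2 .
\end{equation}
The constant $R_0$ does not depend on the filtered space or on $m$, and it may be taken the same for all $\eps\in(0,1]$.
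\end{Proposition}

\begin{proof}
Fix $R>0$ and a Lipschitz function $\chi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,R]$ and to $0$ on $[R+1,\infty)$. Lemma \ref{energy}(ii) provides a solution of \eqref{lin} with $F_t=-\chi_t\hh(u_t,m_t)$, $\chi_t=\chi(\|u_t\|)$, and $u_T=g(\cdot,m_T)$. We estimate it with constants independent of $R$.

We begin with $Du$. Enlarge the space by an independent Brownian motion $B$. Let $X$ start from $x$ at time $t$, with the feedback $\alpha_r=\chi_r\bb(u_r,m_r)(X_r)$, which is bounded and Lipschitz continuous in the state thanks to the cutoff. Set $p_r=Du_r(X_r)$. By \eqref{IW} for $\partial_iu$, the drift of the $i$-th component of $p$ is
$$\chi_r\,\partial_{x_i}H(X_r,p_r,m_r)-\eps\sum_k(\partial_i\sigma_k\cdot Dv_r^k)(X_r),$$
and $d[p,W^k]=\pi^kdr$, where $\pi^k=(Dv^k+\eps D^2u\,\sigma_k)(X)$. By the second identity in \eqref{cov} we may replace $Dv^k(X)$ by $\pi^k$ in the drift, which is therefore bounded by $C(1+|p|+|\pi|_{\ell^2})$. Since $d[p]\ge|\pi|^2_{\ell^2}dr$, we obtain $d|p|^2\succeq-C(1+|p|^2)dr$. As $\sup_r|p_r|^2$ is integrable,
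$$|Du_t(x)|^2\le e^{CT}\big(1+\|D_xg\|^2_\infty\big)\quad\text{a.s.}$$
By continuity in $x$ and right continuity in $t$, this holds a.s.\ for all $(t,x)$.

Now \eqref{moser} gives $2|\langle u,F\rangle|\le\nu\|u\|_{s+2}^2+C(1+\|u\|^2)$. By \eqref{en}, $e^{Ct}(1+\|u_t\|^2)-c[M]_t$ is a submartingale for a suitable $C$. Since $\|u_T\|$ is bounded, $\sup_t\|u_t\|$ and $\E[M]_T$ are bounded by a constant independent of $R$. If $R$ is larger than this constant then $\chi_t\equiv1$, and $u$ solves \eqref{HJ}. The bounds on $\bb$ follow from \eqref{moser} and $\cH\subset C^1$.
\end{proof}

Next we change the probability. Let $\beta$ be progressively measurable, with $|\beta_t|_\cH\le R_0$, and consider
\begin{equation}\label{HJb}
du=-\big(a\Delta u+\eps\cK v-\hh(u,m)+\eps^{-1}\beta\cdot v\big)dt+dM,\qquad u_T=g(\cdot,m_T).
\end{equation}
Under $\cE(\eps^{-1}\int\beta\,dW)\PP$, the process $W-\eps^{-1}\int\beta\,dt$ is a Brownian motion and $M^\perp$ is still a local martingale. So the bounded solutions of \eqref{HJb} are the bounded solutions of \eqref{HJ} for this probability and this Brownian motion, with the same $v$. In particular, \eqref{HJb} has a solution that satisfies the first bound in \eqref{R0}. From now on constants may depend on $\eps$.

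\begin{Lemma}\label{diff}
Let $u,u'$ be bounded solutions of \eqref{HJb}, with data $(\beta,m)$ and $(\beta',m')$. Assume either that $m=m'$ or that Hypothesis \ref{H2} holds. Set $w=u-u'$ and $\rho_t=\dd(m_t,m_t')$. Then, with $C$ depending on the bounds for $u$ and $u'$,
\begin{gather}
\E_t\int_t^T\|v'\|^2dr\le C,\qquad 0\le t\le T,\label{bmo}\\
d\|w\|^2\succeq-C(1+\|v'\|)\big(\|w\|^2+|\beta-\beta'|_\cH^2+\rho^2\big)dt.\label{dw}
\end{gather}
\end{Lemma}

\begin{proof}
For $u'$ we have $2|\langle u',F\rangle|\le\nu\|u'\|_{s+2}^2+\frac c2\|v'\|^2+C$. So \eqref{en} gives $d\|u'\|^2\succeq(\frac c2\|v'\|^2-C)dt$, and \eqref{bmo} follows by localization. The difference $w$ solves \eqref{lin} with
$$F=\big(\hh(u',m')-\hh(u,m)\big)+\eps^{-1}\beta\cdot(v-v')+\eps^{-1}(\beta-\beta')\cdot v' .$$
The contributions of the three terms to $2\langle w,F\rangle$ do not exceed, respectively,
$$\nu\|w\|^2_{s+2}+C(\|w\|^2+\rho^2),\qquad c\|v-v'\|^2+C\|w\|^2,\qquad C\|v'\|\big(\|w\|^2+|\beta-\beta'|^2_\cH\big).$$
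Hence \eqref{dw} follows from \eqref{en}.
\end{proof}

We call \emph{closed equation} the problem \eqref{HJb} with the additional requirement $\beta=\bb(u,m)$.

\begin{Proposition}\label{closed}
For every environment, each of \eqref{HJ}, \eqref{HJb} and the closed equation has exactly one bounded solution. Under Hypothesis \ref{H2}, the solutions $u,u'$ of the closed equation in two environments $m,m'$ satisfy, for every $p>1$,
\begin{equation}\label{stab}
\|u_t-u_t'\|^2\le C_p\Big(\E_t\sup_{r\in[t,T]}\dd(m_r,m_r')^{2p}\Big)^{1/p}.
\end{equation}
\end{Proposition}

\begin{proof}
Take $m=m'$ in Lemma \ref{diff}. Let $\varphi(t)$ and $\psi(t)$ be the essential suprema of $\sup_{r\ge t}\|w_r\|^2$ and of $\sup_{r\ge t}|\beta_r-\beta_r'|_\cH^2$. Since $w_T=0$, estimates \eqref{bmo}, \eqref{dw} and the Cauchy--Schwarz inequality give $\varphi(t)^2\le C\int_t^T(\varphi^2+\psi^2)dr$. By the Gronwall Lemma,
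\begin{equation}\label{picard}
\varphi(t)^2\le C\int_t^T\psi(r)^2dr .
\end{equation}
This proves uniqueness for \eqref{HJb}, and for \eqref{HJ}, which is the case $\beta=0$. Denote the solution by $u^\beta$. The map $\beta\mapsto\bb(u^\beta,m)$ preserves the set of the progressively measurable processes bounded by $R_0$. By \eqref{picard}, its $n$-th iterate has Lipschitz constant at most $((CT)^n/n!)^{1/4}$ for the uniform norm. So it has a unique fixed point, and the closed equation has a unique bounded solution.

For two solutions of the closed equation we have $|\beta-\beta'|_\cH\le C(\|w\|+\rho)$, so that
$$d\|w\|^2\succeq-C_1(1+\|v'\|)(\|w\|^2+\rho^2)\,dr .$$
Set $A_r=\exp(C_1\int_t^r(1+\|v'\|))$. Then $A_r\|w_r\|^2+\int_t^r\rho^2dA$ is a local submartingale on $[t,T]$, dominated by $CA_T$. By \eqref{bmo}, $\E_r\int_r^{r+h}\|v'\|\le C\sqrt h$. Khas'minskii's lemma, applied on short consecutive intervals, then gives $\E_tA_T^q\le C_q$ for every $q<\infty$. Since $\|w_T\|\le C\rho_T$, we get $\|w_t\|^2\le C\,\E_t[A_T\sup_{r\ge t}\rho_r^2]$, and the H\"older inequality yields \eqref{stab}.
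\end{proof}

\section{Mean field games}

A \emph{set-up} is a probability space with two filtrations $\cG_t\subset\cF_t$ satisfying the usual conditions, an $\cF_0$-measurable $\xi$ with law $m_0$, and an $(\cF_t)$-Brownian motion $(B,W)$, such that
\begin{itemize}
\item[(a)] $W$ is $(\cG_t)$-adapted, and $(\xi,B)$ is independent of $\cG_T$;
\item[(b)] every $(\cG_t)$-martingale is an $(\cF_t)$-martingale.
\end{itemize}
The filtration $(\cG_t)$ is the common information, and environments are $(\cG_t)$-adapted. Condition (b) is the usual compatibility condition \cite{CD,CDL}. A \emph{control} is an $(\cF_t)$-progressively measurable process $\alpha$ with $\E\int_0^T|\alpha|^2dt<\infty$. If $X$ is the corresponding solution of \eqref{state}, then by (b) we have $\Law(X_t|\cG_t)=\Law(X_t|\cG_T)$, and this process has a continuous version.

An \emph{equilibrium} consists of a set-up, an environment $m$ and a control $\alpha$ that minimizes $J(\cdot\,;m)$ on this set-up, such that $m_t=\Law(X_t|\cG_t)$ for every $t$.

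Given an environment $m$, let $u$ be the bounded solution of \eqref{HJ}. We associate with $m$ the objects
\begin{equation}\label{tilde}
b_t=\bb(u_t,m_t),\qquad\widetilde W_t=W_t+\frac1\eps\int_0^tb_r\,dr,\qquad\QQ=\cE\Big(-\frac1\eps\int b\,dW\Big)\PP .
\end{equation}
They are well defined because $b$ is bounded in $\cH$, by Proposition \ref{reg}. Under $\QQ$, the process $\widetilde W$ is a Brownian motion, and $u$ solves the closed equation driven by $\widetilde W$. We denote by $\bar X$ the solution of \eqref{state} with the feedback $\bar\alpha_t=b_t(\bar X_t)$.

\begin{Lemma}\label{best}
The control $\bar\alpha$ minimizes $J(\cdot\,;m)$. For every control $\alpha$, with state $X$,
\begin{equation}\label{gap}
\E\Big[\sup_t|X_t-\bar X_t|^2+\int_0^T|\alpha_t-\bar\alpha_t|^2dt\Big]\le C\,\E\int_0^T|\alpha_t-b_t(X_t)|^2dt\le C'\big(J(\alpha;m)-J(\bar\alpha;m)\big).
\end{equation}
Moreover, $\Law(\bar X_t|\cG_t)=\Phi_t(\widetilde W)$.
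\end{Lemma}

\begin{proof}
Since $c_0^{-1}I\le D^2_\alpha L\le c_0I$, we have
\begin{equation}\label{fenchel}
\frac1{2c_0}|\alpha+D_pH|^2\le L(x,\alpha,m)+\alpha\cdot p+H(x,p,m)\le\frac{c_0}2|\alpha+D_pH|^2 .
\end{equation}
By (a) and (b), formula \eqref{IW} holds with $z=0$. Its local martingale part is a martingale, because $u_t(X_t)$ is bounded and the drift is integrable. Therefore
$$J(\alpha;m)=\E\,u_0(\xi)+\E\int_0^T\big(L(X,\alpha,m)+\alpha\cdot Du(X)+H(X,Du(X),m)\big)dt .$$
By \eqref{fenchel}, $J(\bar\alpha;m)=\E u_0(\xi)$ and the second inequality in \eqref{gap} holds. The first one follows from the Gronwall Lemma, since $b_t$ and $(\sigma_k)$ are Lipschitz continuous.

Since $b=\sum_kb^k\sigma_k$, we have
\begin{equation}\label{free}
d\bar X_t=\sqrt{2\nu}\,dB_t+\eps\sum_k\sigma_k(\bar X_t)\,d\widetilde W^k_t ,
\end{equation}
and $(B,\widetilde W)$ is an $(\cF_t)$-Brownian motion under $\QQ$. So $\bar X$ is the process $Y^{0,\xi}$ driven by $(B,\widetilde W)$. The density $d\QQ/d\PP$ is $\cG_T$-measurable, so the conditional laws given $\cG_T$ are the same under $\PP$ and $\QQ$. In particular $(\xi,B)$ is independent of $\cG_T$ under $\QQ$, while $\widetilde W$ is $\cG_T$-measurable. The last statement follows.
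\end{proof}

Consider now the closed equation in the filtration generated by a Brownian motion $\widetilde W$, with the environment $\Phi(\widetilde W)$. Its solution $u^*$ is a functional of $\widetilde W$, and so is
$$b^*(\widetilde W):=\bb(u^*,\Phi(\widetilde W)).$$
By the martingale representation theorem, $M^\perp=0$ here. Hence $u^*$ is also the solution in every larger filtration for which $\widetilde W$ is a Brownian motion.

\begin{Theorem}\label{main}
Under Hypothesis \ref{H1}, for all $T,\nu,\eps>0$ and $m_0\in\sP$ there exists an equilibrium. The law of $(\xi,B,W,X,\alpha,m)$ is the same for all equilibria.
\end{Theorem}

\begin{proof}
Let $\xi,B,\widetilde W$ be independent under a probability $\QQ$. Let $(\cF_t)$ be their augmented filtration, and $(\cG_t)$ that of $\widetilde W$. Set
\begin{equation}\label{eq}
m=\Phi(\widetilde W),\qquad b=b^*(\widetilde W),\qquad W=\widetilde W-\frac1\eps\int b\,dt,\qquad\PP=\cE\Big(\frac1\eps\int b\,d\widetilde W\Big)\QQ .
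\end{equation}
Under $\PP$, the pair $(\xi,B)$ keeps its law and is independent of $\cG_T$, and $(B,W)$ is a Brownian motion. So we have a set-up. On it $u^*$ solves \eqref{HJ}, and the objects \eqref{tilde} associated with $m$ are the ones we started from. By Lemma \ref{best}, $\bar\alpha$ is optimal and $\Law(\bar X_t|\cG_t)=\Phi_t(\widetilde W)=m_t$. Thus $(m,\bar\alpha)$ is an equilibrium.

Conversely, let $(m,\alpha)$ be an equilibrium on any set-up, and define $b,\widetilde W,\QQ$ by \eqref{tilde}. Lemma \ref{best} gives $\alpha=\bar\alpha$, $X=\bar X$, and hence $m=\Phi(\widetilde W)$. Under $\QQ$, both $u$ and $u^*$ are bounded solutions of the closed equation in the filtration $(\cG_t)$, with this environment. They coincide by Proposition \ref{closed}, so that $b=b^*(\widetilde W)$ and all the identities \eqref{eq} hold. Together with \eqref{free}, they express $W,X,\alpha,m$ and $d\PP/d\QQ$ as fixed functionals of $(\xi,B,\widetilde W)$. The law of this triple under $\QQ$ does not depend on the equilibrium, and the statement follows.
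\end{proof}

\begin{Theorem}\label{strong}
Assume also Hypothesis \ref{H2}. There is a deterministic function $U$ such that
\begin{equation}\label{U}
\|U(t,\cdot,\mu)-U(t,\cdot,\mu')\|\le C\,\dd(\mu,\mu'),\qquad\|U(t,\cdot,\mu)-U(t',\cdot,\mu)\|_{s-1}\le C|t-t'|^{1/2},
\end{equation}
and $u_t=U(t,\cdot,m_t)$ in every equilibrium. Every set-up carries exactly one equilibrium, and its flow $m$ is adapted to the filtration of $W$.
\end{Theorem}

\begin{proof}
We work under $\QQ$. Let $u^{t,\mu}$ solve the closed equation on $[t,T]$ with the environment $\Phi^{t,\mu}(\widetilde W)$. It is adapted to the increments of $\widetilde W$ after time $t$, so $U(t,\cdot,\mu):=u_t^{t,\mu}$ is deterministic. The first estimate in \eqref{U} follows from \eqref{stab} with $p=2$ and from \eqref{flow}.

Let $t_0\le t$ and $\mu_t=\Phi_t^{t_0,\mu}$. By the flow property and the independence of the increments of $\widetilde W$, the same two estimates give
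$$\|u_t^{t_0,\mu}-U(t,\cdot,\mu')\|\le C\,\dd(\mu_t,\mu')\quad\text{a.s.}$$
Letting $\mu'$ vary in a countable dense set we obtain $u_t^{t_0,\mu}=U(t,\cdot,\mu_t)$. In particular $u_t=U(t,\cdot,m_t)$ in every equilibrium. Equation \eqref{HJb} and estimate \eqref{bmo} give $\|\E^\QQ(u_t^{t_0,\mu}-u^{t_0,\mu}_{t_0})\|_{s-1}\le C(t-t_0)^{1/2}$. Since $\E^\QQ\dd(\mu_t,\mu)\le C(t-t_0)^{1/2}$, the second estimate in \eqref{U} follows.

So, in every equilibrium, $X$ solves \eqref{state} with
$$\alpha_t=-D_pH\big(X_t,D_xU(t,X_t,m_t),m_t\big),\qquad m_t=\Law(X_t|\cG_t).$$
This is a conditional McKean--Vlasov equation with bounded Lipschitz coefficients. Since $\E\,\dd(m_t,m'_t)^2\le\E|X_t-X_t'|^2$, it has a unique solution on each set-up, obtained by Picard iteration. By (a), the conditional laws of the iterates are adapted functionals of $W$ that do not depend on the set-up. Hence the same holds for $m$.

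It follows that in the equilibrium \eqref{eq} the processes $b$, $\widetilde W$, and then $u^*$ and its integrand $v$, are adapted functionals of $W$. Evaluating these functionals on any other set-up gives a bounded solution of \eqref{HJ} there, and hence an equilibrium, by Lemma \ref{best}.
\end{proof}

For the applications we need a quantitative form of uniqueness. It involves only the setting of Section \ref{back}, in which \eqref{tilde} makes sense.

\begin{Proposition}\label{approx}
Assume Hypothesis \ref{H2}. Let $m$ be an environment, let $b,\widetilde W,\QQ$ be given by \eqref{tilde}, and set
$$m^*=\Phi(\widetilde W),\qquad b^*=b^*(\widetilde W),\qquad\PP^*=\cE\Big(\frac1\eps\int b^*d\widetilde W\Big)\QQ .$$
Under $\PP^*$, the pair $(m^*,b^*)$ has the law of the equilibrium flow and feedback. If $\E\sup_t\dd(m_t,m^*_t)^2\le\delta^2$, then for every $\theta\in(0,1)$
$$\E\int_0^T|b_t-b^*_t|_\cH^2\,dt+\|\PP-\PP^*\|_{TV}^2\le C_\theta\,\delta^{2\theta}.$$
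\end{Proposition}

\begin{proof}
The first statement is \eqref{eq}. Since $b$ is bounded, the densities $d\PP/d\QQ$ and $d\QQ/d\PP$ have bounded moments of every order. So for $0\le Z\le1$ and $p>1$ we have $\E^\QQ Z\le C_p(\E Z)^{1/p}$ and $\E Z\le C_p(\E^\QQ Z)^{1/p}$. We may assume $\delta\le1$. The variable $\rho=\sup_t\dd(m_t,m_t^*)$ is bounded, hence $\E^\QQ\rho^{2p}\le C\,\E^\QQ\rho^2\le C\delta^{2/p}$. Under $\QQ$, $u$ and $u^*$ solve the closed equation with the environments $m$ and $m^*$. By \eqref{stab},
$$\E^\QQ\int_0^T|b-b^*|_\cH^2dt\le C\delta^{2/p^2},\qquad\text{so that}\qquad\E\int_0^T|b-b^*|_\cH^2dt\le C\delta^{2/p^3}.$$
We choose $p^3=1/\theta$. The relative entropy of $\PP$ with respect to $\PP^*$ is $(2\eps^2)^{-1}\E\int_0^T|b-b^*|_\cH^2dt$, and Pinsker's inequality ends the proof.
\end{proof}

\section{Applications}\label{appl}

In this section both Hypotheses \ref{H1} and \ref{H2} are assumed.

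\subsection{Games with $N$ players}

We describe the game in the weak formulation. Let $\xi^1,\dots,\xi^N$, with law $m_0$, and the Brownian motions $\widehat B^1,\dots,\widehat B^N,W$ be independent under $\PP^0$. Let
$$dX^i_t=\sqrt{2\nu}\,d\widehat B_t^i+\eps\sum_k\sigma_k(X_t^i)\,dW_t^k,\quad X_0^i=\xi^i,\qquad m^N_t=\frac1N\sum_{i=1}^N\delta_{X^i_t}.$$
Let $(\cG_t)$ be the augmented filtration of $(X^1,\dots,X^N,W)$, to which the $\widehat B^i$ are adapted. Fix any $R\ge R_0$. A \emph{strategy} is a $(\cG_t)$-progressively measurable process in $\R^d$, bounded by $R$. So each player may react to the whole past of all the others. A profile $\boldsymbol\alpha=(\alpha^1,\dots,\alpha^N)$ defines the probability
$$\PP^{\boldsymbol\alpha}=\cE\Big((2\nu)^{-1/2}\sum_i\int\alpha^i\cdot d\widehat B^i\Big)\PP^0 .$$
Under it, $X^i$ solves \eqref{state} with the drift $\alpha^i$ and the Brownian motion $B^i=\widehat B^i-(2\nu)^{-1/2}\int\alpha^idt$. The cost $J^i(\boldsymbol\alpha)$ is given by \eqref{cost} with $X^i,\alpha^i,m^N$ and $\PP^{\boldsymbol\alpha}$. The profile is a \emph{closed-loop $\eta$-Nash equilibrium} if no player can lower her cost by more than $\eta\ge0$ by changing her own strategy.

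\begin{Theorem}\label{Nash}
Let $m$ be the equilibrium flow of the mean field game. For every $\theta\in(0,1)$ there is $C_\theta$, independent of $N$ and $\eta$, such that \eqref{rate} holds for every closed-loop $\eta$-Nash equilibrium and every function $\Psi$ on $C([0,T];\sP)$ that is $1$-Lipschitz for the uniform distance.
\end{Theorem}

\begin{proof}
Let $\PP=\PP^{\boldsymbol\alpha}$. Let $u$ solve \eqref{HJ} in the filtration $(\cG_t)$ with the environment $m^N$, and define $b,\widetilde W,\QQ$ by \eqref{tilde}. We first show that most players almost use the feedback $b$. As in \cite{La}, the reason is that the deviations of different players act on orthogonal noises.

Define $z^i$ by $d[M,B^i]=z^idt$, and set $\zeta_i^2=\E\int_0^T\|z^i\|^2dt$. By orthogonality and \eqref{R0}, $\sum_i\zeta_i^2\le\E[M]_T\le R_0^2$. Formulae \eqref{IW} and \eqref{fenchel} give
\begin{equation}\label{low}
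J^i(\boldsymbol\alpha)\ge\E u_0(\xi^i)+\frac1{2c_0}\E\int_0^T|\alpha^i_t-b_t(X^i_t)|^2dt-C\zeta_i .
\end{equation}
Let player $i$ switch to the strategy $\gamma^i_t=b_t(X^i_t)$, which is admissible since $R\ge R_0$. The new probability is $\PP^i=\cE((2\nu)^{-1/2}\int(\gamma^i-\alpha^i)\cdot dB^i)\PP$. It agrees with $\PP$ on $\cG_0$, and its density is bounded in $L^2(\PP)$ independently of $N$. By \eqref{IW} and the Girsanov Theorem, the drift of $u_t(X_t^i)$ under $\PP^i$ is
$$\big(\gamma^i\cdot Du+\hh(u,m^N)+\sqrt{2\nu}\dv z^i+(2\nu)^{-1/2}(\gamma^i-\alpha^i)\cdot z^i\big)(X^i).$$
The first two terms add up to $-L(X^i,\gamma^i,m^N)$. By the Cauchy--Schwarz inequality, the new cost is at most $\E u_0(\xi^i)+C\zeta_i$. Comparing with \eqref{low} and averaging over $i$, we find
\begin{equation}\label{most}
\frac1N\sum_i\E\int_0^T|\alpha^i_t-b_t(X^i_t)|^2dt\le C(\eta+N^{-1/2}).
\end{equation}

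Let $\bar X^i$ solve \eqref{state} with $\xi^i,B^i,W$ and the feedback $b$, and let $\bar m^N$ be the empirical flow of the $\bar X^i$. By \eqref{most} and the Gronwall Lemma,
\begin{equation}\label{first}
\E\sup_t\dd(m^N_t,\bar m_t^N)^2\le C(\eta+N^{-1/2}).
\end{equation}
Under $\QQ$, the $\xi^i$, the $B^i$ and $\widetilde W$ are independent, and $\bar X^i$ solves \eqref{free}. So, given $\widetilde W$, the $\bar X^i$ are independent and identically distributed, with marginals $m^*_t=\Phi_t(\widetilde W)$. By \cite[Thm.~1]{FG}, the conditional mean of $\dd(\bar m^N_t,m^*_t)$ is at most $CN^{-1/\max\{d,3\}}$. By the bounded differences inequality, the deviation from this mean is sub-Gaussian with variance parameter $C/N$. Its maximum over the times $jT/N$, $0\le j\le N$, has therefore $L^4(\QQ)$ norm at most $C(\log(2N)/N)^{1/2}$. The $1/3$-H\"older norms of the paths $\bar X^i$ have bounded fourth moments, so the intermediate times add at most $CN^{-1/3}$. Altogether,
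$$\big\|\sup_t\dd(\bar m^N_t,m^*_t)\big\|_{L^2(\PP)}\le C\big\|\sup_t\dd(\bar m^N_t,m^*_t)\big\|_{L^4(\QQ)}\le CN^{-1/\max\{d,3\}}.$$
By this estimate and \eqref{first}, Proposition \ref{approx} applies to $m^N$, with $\delta=C(\sqrt\eta+N^{-1/\max\{d,4\}})$. Since $\sP$ has finite diameter,
$$|\E\Psi(m^N)-\E^{\PP^*}\Psi(m^*)|\le\min\{\delta,C\}+C\|\PP-\PP^*\|_{TV}\le C_\theta\delta^\theta,$$
which is \eqref{rate}.
\end{proof}

\subsection{Potential games with vanishing common noise}

Here $H(x,p,m)=H_0(x,p)-f(x,m)$, so that $L=L_0(x,\alpha)+f(x,m)$. We assume that there is $V_f:\sP\to\R$ with
$$V_f(\mu')-V_f(\mu)=\int_0^1\!\int_\T f(x,(1-h)\mu+h\mu')\,(\mu'-\mu)(dx)\,dh,$$
and that $g$ has a potential $V_g$ in the same sense. Our hypotheses imply that $V_f$ and $V_g$ are Lipschitz continuous, that $L_0\ge|\alpha|^2/C-C$, and that
\begin{equation}\label{L0}
|D_xL_0|+|D_\alpha L_0|\le C(1+|\alpha|).
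\end{equation}
For a flow $\mu$ and a feedback $\beta$ we set
$$\mathcal C(\mu,\beta)=\int_0^T\Big(\int_\T L_0(x,\beta_t(x))\,\mu_t(dx)+V_f(\mu_t)\Big)dt+V_g(\mu_T).$$
If $\beta\in L^\infty(0,T;W^{1,\infty}(\T;\R^d))$, let $\mu^\beta_t$ be the law of the solution of $dZ=\beta_t(Z)dt+\sqrt{2\nu}\,dB$, $Z_0=\xi$, and let $I(\beta)=\mathcal C(\mu^\beta,\beta)$. The equilibria of the game without common noise are the critical points of $I$, see \cite{LL}. They need not be minimizers.

\begin{Theorem}\label{select}
Let $m^\eps$ and $b^\eps$ be the equilibrium flow and feedback. There is $C$ such that for every $\eps\in(0,1]$
\begin{equation}\label{sel}
\E\sup_t\dd(m_t^\eps,\mu_t^{b^\eps})\le C\eps,\qquad\E\,I(b^\eps)\le\inf I+C\eps .
\end{equation}
The laws of the $m^\eps$ are relatively compact as $\eps\to0$, and every limit point is concentrated on the flows $\mu^\beta$ such that $\beta$ minimizes $I$.
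\end{Theorem}

\begin{proof}
Fix $\eps$. For a control $\alpha$ on any set-up, with $m_t=\Law(X_t|\cG_t)$, let
$$\mathcal J(\alpha)=\E\Big[\int_0^T\big(L_0(X_t,\alpha_t)+V_f(m_t)\big)dt+V_g(m_T)\Big].$$
We claim that the equilibrium minimizes $\mathcal J$ over all set-ups and controls.

Let $h\in(0,1)$ and $\mathcal J(\alpha)\le\inf\mathcal J+h^2$. Let $\bar\alpha$ be the best response to $m$ given by Lemma \ref{best}; its conditional flow is $m^*=\Phi(\widetilde W)$. Add to $\cF_0$ an independent event of probability $h$, and use $\bar\alpha$ on this event and $\alpha$ on its complement. The resulting flow is $(1-h)m+hm^*$. Since $f$ and $g$ are Lipschitz continuous in the measure, the resulting value of $\mathcal J$ is at most
$$\mathcal J(\alpha)+h\big(J(\bar\alpha;m)-J(\alpha;m)\big)+Ch^2 .$$
It is also at least $\mathcal J(\alpha)-h^2$, so that $J(\alpha;m)-J(\bar\alpha;m)\le Ch$. By \eqref{gap}, $\E\sup_t\dd(m_t,m_t^*)^2\le Ch$. Using first \eqref{gap} and \eqref{L0}, and then Proposition \ref{approx}, we get as $h\to0$
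$$\mathcal J(\alpha)=\E\,\mathcal C(m^*,b)+o(1)=\E^{\PP^*}\mathcal C(m^*,b^*)+o(1)=\E\,\mathcal C(m^\eps,b^\eps)+o(1).$$
So $\inf\mathcal J=\E\,\mathcal C(m^\eps,b^\eps)$, and the claim is proved.

In the rest of the proof the constants are independent of $\eps\in(0,1]$. Let $X$ be the equilibrium state, and let $dZ=b_t^\eps(Z)dt+\sqrt{2\nu}\,dB$, $Z_0=\xi$. By (a), $\Law(Z_t|\cG_T)=\mu_t^{b^\eps}$. Since $R_0$ does not depend on $\eps$, we have $\E\sup_t|X_t-Z_t|\le C\eps$. This gives the first estimate in \eqref{sel}, and also
$$\E\,I(b^\eps)\le\E\,\mathcal C(m^\eps,b^\eps)+C\eps=\inf\mathcal J+C\eps .$$
On the other hand, let $I(\beta)\le\inf I+1$, let $Z$ be the process that defines $\mu^\beta$, and use $\alpha_t=\beta_t(Z_t)$ as a control in \eqref{state}. Then $\E\int_0^T|\alpha|^2dt\le C$ and $X-Z=\eps\sum_k\int\sigma_k(X)dW^k$. By \eqref{L0}, $\inf\mathcal J\le I(\beta)+C\eps$, and the second estimate in \eqref{sel} follows.

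Finally, the set $\{\beta:|\beta_t|_\cH\le R_0\text{ a.e.}\}$ is compact and metrizable for the weak topology of $L^2(0,T;\cH)$. If $\beta^n\to\beta$ in this set, then $\int_0^t(\beta^n_r-\beta_r)(Z_r)dr\to0$ uniformly in $t$, for every continuous path $Z$. By the Gronwall Lemma the corresponding processes $Z^n$ converge uniformly to $Z$, and $\beta^n(Z^n)$ converges weakly to $\beta(Z)$. So $\beta\mapsto\mu^\beta$ is continuous, and $I$ is lower semicontinuous because $L_0$ is convex in $\alpha$. By \eqref{sel}, every limit point of the laws of the $b^\eps$ is concentrated on minimizers of $I$, and the last statement follows.
\end{proof}

\begin{Remark}
{\em The choice of the noise matters. Take $d=1$, $L_0=|\alpha|^2/2$, $g=0$, $m_0$ uniform, and
$$f(x,m)=-K\int_\T\cos(x-y)\,m(dy),\qquad V_f(m)=-\frac K2\Big|\int_\T e^{ix}m(dx)\Big|^2 .$$
Without common noise, the constant flow $m_t=m_0$ is an equilibrium, with $I=0$. For large $K$ the feedback $-\sin x$ has negative cost, so the minimizers of $I$ give other equilibria. The data are translation invariant. Therefore all these equilibria survive the usual additive common noise $\eps\,dW_t$, whatever its intensity: it is enough to translate them by $\eps W_t$. With the noise \eqref{noise} the equilibrium is unique for every $\eps>0$, and by Theorem \ref{select} the constant flow is discarded as $\eps\to0$.}
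\end{Remark}

\end{document}
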